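\documentclass{amsart}
\usepackage[margin=1.5in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks]{hyperref}

\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\mf}[1]{\mathfrak{#1}}
\newcommand{\leg}[2]{\left(\frac{#1}{#2}\right)}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\cor}{cor}
\DeclareMathOperator{\loc}{loc}
\DeclareMathOperator{\vol}{vol}

\numberwithin{equation}{subsection}

\theoremstyle{plain}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{proposition}[subsubsection]{Proposition}

\theoremstyle{definition}
\newtheorem{example}[subsubsection]{Example}
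\newtheorem{remark}[subsubsection]{Remark}

\title[\'Etale covers of small Mordell--Weil rank]{Every curve of genus at least two has \'etale covers of small Mordell--Weil rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a smooth projective curve of genus at least two over an arbitrary number field has geometrically connected finite \'etale covers, defined over the same field, for which the ratio of the Mordell--Weil rank to the genus is arbitrarily small. This answers a question of Ellenberg. The proof rests on a bound for the $2$-Selmer groups of many abelian varieties at once in a thin family of quadratic twists. The bound requires no hypothesis on the Galois action on torsion points.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Chabauty's method \cite{Chabauty} applies to a curve when the Mordell--Weil rank of its Jacobian is smaller than its genus. This inequality can fail for a curve and hold for its \'etale covers, a fact that has been put to use in many examples \cite{CoombesGrant,Wetherell}. Ellenberg \cite[Question A]{Ellenberg} asked whether every curve $X$ over a number field $F$ admits an \'etale cover $Y/F$ with
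\[ \rank J_Y(F) < \dim J_Y . \]
He proved that, under mild conditions, the rank in a pro-$p$ tower of covers is at most a constant multiple of the genus. To our knowledge, bounds of this type are the best that were available for a general curve and a general field. The main result of this paper (Theorem \ref{theorem.covers}) answers the question for every curve of genus at least two over every number field, and shows that the ratio of rank to genus can be made to tend to zero.

A descent that only counts cohomology classes unramified outside a fixed set of primes cannot give such a result: by the Euler characteristic formula, the group being counted has dimension at least $[F:\mathbb{Q}]\dim J_Y$. We instead vary the $F$-form of a cover with elementary abelian Galois group of exponent $2$. This twists all of its Prym varieties simultaneously, and we show that some form makes their Selmer groups small on average (Theorem \ref{theorem.twists}).

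\subsection{Statement of the main results}
Curves are smooth, projective, and geometrically connected. We write $g_Y$ for the genus of a curve $Y$ and $J_Y$ for its Jacobian. Throughout, $F$ is a number field.

\subsubsection{\'Etale covers}
Our main result is the following.

\begin{maintheorem}\label{theorem.covers}
Let $X/F$ be a curve of genus $g \geq 2$. There is a constant $C$ and there are geometrically connected finite \'etale covers $Y \to X$, defined over $F$ and of arbitrarily large genus, such that
\[ \rank J_Y(F) \leq C\, \frac{g_Y}{(\log g_Y)^{1/(2g)}} . \]
\end{maintheorem}

\begin{remark}\label{remark.scope}
The hypothesis $g \geq 2$ is necessary, as an elliptic curve of positive rank shows. Theorem \ref{theorem.covers} concerns the existence of a cover, which is what the question asks for. To determine $X(F)$ by descent and Chabauty's method one needs the rank inequality for \emph{every} twist of a cover to which a rational point lifts. We do not prove that stronger statement. Our covers are twists ramified at auxiliary primes, and we do not claim that they have rational points.
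\end{remark}

\subsubsection{Thin families of quadratic twists}\label{sss.thin}
Let $L/F$ be a finite Galois extension with group $G$, and let $N$ be a finite $\F_2[G]$-module. For a non-zero $\chi \in N^\vee=\Hom(N,\F_2)$, let $K_\chi \subseteq L$ be the fixed field of the stabilizer of $\chi$. Restricting a class $\xi \in H^1(F,N)$ to $K_\chi$ and applying $\chi$ gives a character $\chi\xi \in H^1(K_\chi,\F_2)$. For an abelian variety $P/K_\chi$, we write $P^{\chi\xi}$ for the corresponding quadratic twist. When $[K_\chi:F]$ is large, the characters $\chi\xi$ form a small subset of all quadratic characters of $K_\chi$.

\begin{maintheorem}\label{theorem.twists}
Let $\chi_1,\ldots,\chi_r \in N^\vee$ be non-zero, and let $P_k/K_{\chi_k}$ be abelian varieties with $P_k[2] \subseteq P_k(L)$. Let $n$ be an integer with $n \geq \dim N$ and $n \geq 2\dim P_k$ for all $k$. Then there is a $\xi \in H^1(F,N)$ such that
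\[ \sum_{k=1}^r \rank P_k^{\chi_k\xi}(K_{\chi_k}) \leq r\left(6n^2+2n\log_2|G|\right). \]
\end{maintheorem}

The bound does not involve the degree of $F$, any class group, or the primes of bad reduction, and it depends on the degrees $[K_{\chi_k}:F]$ only through $\log|G|$.

\begin{remark}\label{remark.earlier}
Describing the $2$-Selmer group of a twist by Legendre symbols, and averaging over those symbols, goes back to Heath-Brown \cite{HeathBrown} and Swinnerton-Dyer \cite{SwinnertonDyer}. Lowering ranks by twisting at well-chosen primes is the method of Mazur and Rubin \cite{MazurRubin,MazurRubinStability}. The closest work is that of Smith \cite{Smith}, who treats general Galois modules in the family of all twists; the expression of a moment as a sum over submodules weighted by Tamagawa ratios comes from that circle of ideas. We prove much less than a distribution, but we work in the thin family of \S\ref{sss.thin} and impose no condition on the Galois modules. The symbols of a prime against its own conjugates are the spins of \cite{FIMR}. We avoid having to control them by a density argument like that of Khare, Larsen, and Ramakrishna \cite{KLR}.
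\end{remark}

\subsubsection{Sketch of proof}
For Theorem \ref{theorem.twists}, we take $\xi$ ramified at many primes that split completely in $L$, with random residues and random mutual Legendre symbols. The expected size of the Selmer group is a sum indexed by submodules of the $2$-torsion of $\Res_{K_\chi/F}P$. There are far too many of these. However, as the number of primes grows, only those survive that are induced from $K_\chi$ and compatible with the action on the $4$-torsion. There are at most $2^{n^2}$ such submodules, and a choice of $P$ in its isogeny class controls the contribution of each.

For Theorem \ref{theorem.covers}, we apply this to the Prym varieties of the double covers of a curve $W$. The result is a rank bound of about $g_W^2$ for each Galois \emph{orbit} of double covers, while each double cover adds $g_W-1$ to the genus. It therefore suffices to find an \'etale cover $W \to X$ for which a typical orbit has many more than $g_W$ elements. A suitably twisted abelian cover of odd degree has this property.

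\subsection{Examples and applications}

\begin{example}[A single abelian variety]
Let $A/F$ have dimension $d\geq 1$. Taking $N=\F_2$, $L=F(A[2])$, and $n=2d$ in Theorem \ref{theorem.twists}, we find that $A$ has a quadratic twist of rank at most $40d^3$.
\end{example}

\begin{example}[Hyperelliptic curves]
If the Galois action on $2$-torsion is large, the bound is much better than that of Theorem \ref{theorem.covers}. Let $X$ be the curve $y^2=f(x)$, where $f$ has degree $2g+1\geq 5$ and Galois group $S_{2g+1}$. There are $g$ Galois orbits of non-zero $2$-torsion points. By Proposition \ref{prop.two-cover}, the pullback of multiplication by $2$ on $J_X$ has a twist $Y$ with
\[ \rank J_Y(F)-\rank J_X(F)=O(g^3\log g), \]
with an absolute implied constant. Here $g_Y=4^g(g-1)+1$.
\end{example}

\begin{example}[Towers]
Theorem \ref{theorem.covers} can be applied again to any of the covers it produces. Thus every curve $X/F$ of genus at least two is the base of a tower $\cdots \to Y_2 \to Y_1 \to X$ of geometrically connected \'etale covers over $F$ with $\rank J_{Y_i}(F)/g_{Y_i} \to 0$.
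\end{example}

\subsection{Outline}
In \S\ref{s.selmer} we describe the Selmer group of a twist by explicit equations. We prove Theorem \ref{theorem.twists} in \S\ref{s.twists} and Theorem \ref{theorem.covers} in \S\ref{s.covers}.

\section{Selmer groups of twists}\label{s.selmer}
Keep the notation of \S\ref{sss.thin}. Fix a non-zero $\chi_0 \in N^\vee$ with $G$-orbit $\Omega$, put $K=K_{\chi_0}$, and let $P/K$ be an abelian variety with $P[2]\subseteq P(L)$. Let $n \geq \max(\dim N, 2\dim P)$.

\subsection{The induced abelian variety}
Let $A=\Res_{K/F}P$. Then $A_L=\prod_{\chi\in\Omega}P_\chi$, where the $P_\chi$ are the conjugates of $P$, and
\[ M:=A[2]=\bigoplus_{\chi\in\Omega}M_\chi \]
is an $\F_2[G]$-module with $\sigma M_\chi=M_{\sigma\chi}$ and $\dim M_\chi\leq n$. We let $a \in N$ act on $M$ as the projector that is multiplication by $\chi(a)$ on $M_\chi$. These projectors, together with the identity, generate the projectors onto the individual $M_\chi$. Hence a $G$-submodule $V_0\subseteq M$ that is stable under every $a\in N$ has the form $\bigoplus_\chi V_\chi$, and is induced from a Galois submodule $V_{\chi_0}\subseteq P[2]$. We call such a submodule \emph{graded}.

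The group $N$ also acts on $A_L$, with $a$ acting on $P_\chi$ by $(-1)^{\chi(a)}$. This action is trivial on $M$. The twist of $A$ by $\xi\in H^1(F,N)$ is $A^\xi=\Res_{K/F}P^{\chi_0\xi}$. Its $2$-Selmer group is a subgroup $\Sel(\xi)\subseteq H^1(F,M)$, and
\begin{equation}\label{eq.rank}
\rank P^{\chi_0\xi}(K) \leq \dim \Sel(\xi).
\end{equation}

Define a homomorphism $\kappa:\Gal(\overline{L}/L)\to\prod_\chi\End(M_\chi)$ by
\[ \gamma y=y+\kappa(\gamma)(2y), \qquad y\in A[4]. \]
For a submodule $V_0\subseteq M$ and a place $v$ of $F$, put
\[ \mc{L}_v(V_0)=\ker\left(H^1(F_v,V_0)\to H^1(F_v,A)\right). \]
This is the preimage of the local Selmer condition $\mc{L}_v(M)$ of $A$.

\begin{lemma}\label{lemma.isogeny}
After replacing $P$ by a $K$-isogenous abelian variety, still with $P[2]\subseteq P(L)$, every graded submodule $V_0\subseteq M$ that is stable under the image of $\kappa$ satisfies
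\[ \prod_v \frac{|\mc{L}_v(V_0)|}{|H^0(F_v,V_0)|}\leq 1 . \]
The factors at finite places $v\nmid 2$ of good reduction for $A$ are equal to $1$.
\end{lemma}
\begin{proof}
For an abelian variety $B/F$ with a non-zero invariant top form $\omega$, put
\[ \vol(B)=\prod_v L_v(B,1)\int_{B(F_v)}|\omega|_v, \]
where we take $L_v=1$ for $v$ infinite. Almost all factors are $1$, and the product is independent of $\omega$ by the product formula. If $\phi:B\to B'$ is an isogeny and $\omega=\phi^*\omega'$, the local integral for $B'$ is that for $B$ multiplied by $|\operatorname{coker}\phi(F_v)|/|\ker\phi(F_v)|$; see \cite[\S I.7]{Milne}. For $\phi:A\to A/V_0$ this quotient is the factor at $v$ in the statement. It is $1$ at odd places of good reduction, and since $L$-factors are isogeny invariants, the product in the statement is $\vol(A/V_0)/\vol(A)$.

By Faltings' theorem \cite{Faltings}, the $K$-isogeny class of $P$ contains finitely many isomorphism classes. Among those whose $2$-torsion is $L$-rational, choose $P$ with $\vol(\Res_{K/F}P)$ maximal. If $V_0$ is graded, then $A/V_0=\Res_{K/F}(P/V_{\chi_0})$. If it is also stable under $\kappa$, then $\Gal(\overline{L}/L)$ acts trivially on
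\[ (A/V_0)[2]=\{y\in A[4] : 2y\in V_0\}/V_0 . \]
Maximality then gives $\vol(A/V_0)\leq\vol(A)$.
\end{proof}

Quadratic twists of isogenous varieties are isogenous, so in proving Theorem \ref{theorem.twists} we may and do assume that the conclusion of Lemma \ref{lemma.isogeny} holds.

\subsection{Auxiliary primes}\label{ss.primes}
Let $S$ be a finite set of places of $F$ containing the infinite places, the places above $2$, those ramified in $L$, and those of bad reduction for $A$. Enlarge $S$ so that the ring $\mc{O}_{L,S}$ of $S$-integers of $L$ is principal. Write $G_S$ for the Galois group of the maximal extension of $F$ unramified outside $S$, and put
\[ T=\prod_{w\mid S}L_w^\times/L_w^{\times 2}. \]

By class field theory, the maximal abelian extension of $L$ of exponent $2$ unramified outside $S$ has Galois group $T/\mc{O}_{L,S}^\times$. If $\pi$ generates a prime $w$ of $\mc{O}_{L,S}$, the Frobenius at $w$ is the class of the image of $\pi$ in $T$. Conversely, every element of $T$ in this class is the image of a generator of $w$. In particular $\kappa$, and the restriction to $L$ of any $c\in H^1(G_S,M)$, can be viewed as homomorphisms on $T$. We write $\kappa(t)$ and $c(t)$ for their values.

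A \emph{system of auxiliary primes} is a finite list of primes $w_i$ of $\mc{O}_{L,S}$ with generators $\pi_i$, lying over distinct primes $\mf{q}_i$ of $F$ that split completely in $L$. Let $t_i\in T$ be the image of $\pi_i$. Taking Legendre symbols with values in $\F_2$, set
\[ s_{ij}=\sum_{\sigma\in G}\leg{\sigma\pi_j}{w_i}\sigma\ \in\F_2[G], \]
where the term $\sigma=1$ is omitted if $i=j$. Let $*$ be the anti-involution of $\F_2[G]$ with $\sigma^*=\sigma^{-1}$. The product formula for the Hilbert symbols of $\sigma\pi_j$ and $\pi_i$ gives, for $i\neq j$,
\begin{equation}\label{eq.reciprocity}
s_{ij}=s_{ji}^*+h(t_i,t_j),
\end{equation}
where $h(t_i,t_j)\in\F_2[G]$ depends only on $t_i$ and $t_j$.

\begin{lemma}\label{lemma.primes}
There is a function $s:T\to\F_2[G]$ with the following property. Given $k \geq 1$, one can prescribe arbitrarily the elements $t_1,\ldots,t_k\in T$ and the elements $s_{ij}\in\F_2[G]$ for $i>j$, and find a system of auxiliary primes with these invariants and with $s_{ii}=s(t_i)$ for all $i$.
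\end{lemma}
\begin{proof}
For $t\in T$, consider the primes $w$ of $\mc{O}_{L,S}$, completely split over $F$, that have a generator $\pi_w$ with image $t$, and fix such a generator for each. These primes have positive Dirichlet density. Hence some value $s(t)$ of $\sum_{\sigma\neq1}\leg{\sigma\pi_w}{w}\sigma$ is taken on a subset $\mc{Q}_t$ of positive upper density.

Let $\mc{Q}$ be any set of primes of $L$ of positive upper density. Call a pair $(w,\pi_w)$ \emph{exceptional} for $\mc{Q}$ if some element of $\F_2[G]$ is the value of
\[ w'\longmapsto\sum_{\sigma\in G}\leg{\sigma\pi_w}{w'}\sigma \]
only on a subset of $\mc{Q}$ of density zero. Suppose there are $e$ exceptional pairs lying over distinct primes of $F$. The $e|G|$ elements $\sigma\pi_w$ are independent modulo squares, as their valuations show. By the Chebotarev density theorem, the upper density of $\mc{Q}$ is then at most $(1-2^{-|G|})^e$. So the exceptional pairs lie over finitely many primes of $F$.

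Start with the sets $\mc{Q}_i=\mc{Q}_{t_i}$. Choose $w_1\in\mc{Q}_1$ not exceptional for any of $\mc{Q}_2,\ldots,\mc{Q}_k$. For $i\geq 2$, replace $\mc{Q}_i$ by its subset of primes that do not lie over $\mf{q}_1$ and give the prescribed $s_{i1}$. These subsets have positive upper density, and we continue by induction.
\end{proof}

\subsection{Equations for the Selmer group}
Let $U$ be a finite $\F_2[G]$-module. For $\pi\in L^\times$ and $x\in U$, we view $\pi\otimes x$ as an element of $H^1(L,U)=L^\times\otimes U$ and put
\[ [\pi,x]=\cor_{L/F}(\pi\otimes x)\in H^1(F,U). \]
Its restriction to $L$ is $\sum_\sigma\sigma\pi\otimes\sigma x$. Put $H^1_S(U)=\bigoplus_{v\in S}H^1(F_v,U)$, and let $\loc$ denote localization to this group. Local corestriction defines a bilinear map $T\times U\to H^1_S(U)$, also written $[t,x]$, with $\loc[\pi,x]=[t,x]$ when $t$ is the image of $\pi$.

Fix a system of auxiliary primes. Every class in $H^1(F,U)$ that is unramified outside $S$ and the $\mf{q}_i$ is uniquely of the form
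\[ c+\sum_j[\pi_j,x_j],\qquad c\in H^1(G_S,U),\ x_j\in U . \]
Indeed, the $x_j$ must be its residues at the $w_j$. Let $\epsilon_i$ be a non-square unit of $F_{\mf{q}_i}=L_{w_i}$. The localization of this class at $\mf{q}_i$ is
\begin{equation}\label{eq.localization}
\pi_i\otimes x_i+\epsilon_i\otimes\Big(c(t_i)+\sum_j s_{ij}x_j\Big).
\end{equation}

For $m\in M$ and $a\in N$, define a linear map
\[ \phi_{m,a}:M\oplus N\to M,\qquad \phi_{m,a}(u,b)=a(u+bm). \]

\begin{lemma}\label{lemma.equations}
Let $a_i\in N$, let $\xi=\sum_i[\pi_i,a_i]$, and suppose that $\loc\xi=0$. Then $\Sel(\xi)$ consists of the classes $c+\sum_i[\pi_i,m_i]$, with $c\in H^1(G_S,M)$ and $m_i\in M$, that satisfy the following conditions, where $v_i=(m_i,a_i)\in M\oplus N$.
\begin{enumerate}
\item $m_i\in a_iM$ for all $i$.
\item $\phi_{m_i,a_i}\big(\sum_j s_{ij}v_j\big)=a_i\big(c(t_i)+\kappa(t_i)m_i\big)$ for all $i$.
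\item $\loc c+\sum_i[t_i,m_i]\in\bigoplus_{v\in S}\mc{L}_v(M)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Outside $S$ and the $\mf{q}_i$, the variety $A^\xi$ has good reduction and the local condition is the unramified one. At $v\in S$ there is an isomorphism $A^\xi_{F_v}\cong A_{F_v}$ that is the identity on $M$, which gives (3).

At $\mf{q}_i$, put $b_i=\sum_js_{ij}a_j$ and $u_i=c(t_i)+\sum_js_{ij}m_j$. By \eqref{eq.localization}, $A^\xi$ is locally the product of the twists of the $P_\chi$ by $d_\chi=\pi_i^{\chi(a_i)}\epsilon_i^{\chi(b_i)}$. If $\chi(a_i)=0$, the twist has good reduction, and the condition is that the $\chi$-component of $m_i$ vanishes. This is (1).

If $\chi(a_i)=1$, inertia acts by $-1$ on the $2$-adic Tate module of the twist. Its rational $2$-primary torsion is therefore $M_\chi$. As $\mf{q}_i$ is odd, the local condition is the image of $M_\chi$ under the Kummer map. Galois acts on the $4$-torsion of the twist through the sum of $\kappa$ and the quadratic character of $d_\chi$, so the image of $x\in M_\chi$ is
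\[ \pi_i\otimes x+\epsilon_i\otimes\big(\chi(b_i)x+\kappa(t_i)x\big). \]
Together these conditions say that $a_i(u_i+b_im_i+\kappa(t_i)m_i)=0$, which is (2).
\end{proof}

\section{Proof of Theorem \ref{theorem.twists}}\label{s.twists}

\subsection{A random twist}
Let $R$ be a large integer, and group the indices $1,\ldots,2R$ into $R$ pairs $\{i,i'\}$. We make the following choices uniformly and independently.
\begin{itemize}
\item For each pair, an element $t_i=t_{i'}\in T$ and an element $a_i=a_{i'}\in N$.
\item For each $i>j$, an element $s_{ij}\in\F_2[G]$.
\end{itemize}
We define $s_{ij}$ for $i<j$ by \eqref{eq.reciprocity}, and put $s_{ii}=s(t_i)$. By Lemma \ref{lemma.primes}, every outcome is realized by a system of auxiliary primes, and so gives a class $\xi=\sum_i[\pi_i,a_i]$. The two members of a pair have the same localization at $S$, so $\loc\xi=0$. By Lemma \ref{lemma.equations}, the order of $\Sel(\xi)$ depends only on the outcome.

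\begin{proposition}\label{prop.moment}
We have $\displaystyle\limsup_{R\to\infty}\E\,|\Sel(\xi)|\leq 2^{4n^2+n}|G|^{2n}$.
\end{proposition}

Theorem \ref{theorem.twists} follows from this. Choose one set $S$ that works for all of the pairs $(\chi_k,P_k)$. The function $s$ and the random class $\xi$ are then the same for all $k$. For large $R$, concavity of the logarithm shows that the expected dimension of each of the $r$ Selmer groups is at most
\[ 4n^2+n+1+2n\log_2|G|\leq 6n^2+2n\log_2|G| . \]
Some outcome makes the sum of the dimensions at most its expectation, and we conclude by \eqref{eq.rank}.

We now prove Proposition \ref{prop.moment}. To a solution $(c,(m_i))$ of the equations of Lemma \ref{lemma.equations}, attach the $G$-submodule $V\subseteq M\oplus N$ generated by the $v_i$. We call $(V,c)$ the \emph{type} of the solution. The set of possible types is finite and independent of $R$. Below, constants in $O(\cdot)$ may depend on anything except $R$ and the outcome.

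\subsection{Negligible types}\label{ss.negligible}
Fix a type $(V,c)$ and put $V_0=V\cap M$. For $a\in N$, let
\[ M(a)=\{m\in aM : (m,a)\in V\}. \]
This is either empty or a coset of $V_0\cap aM$. For $t\in T$ and $m\in M(a)$, put
\[ \omega(t,a,m)=\begin{cases}|\phi_{m,a}(V)|^{-1}&\text{if }a(c(t)+\kappa(t)m)\in\phi_{m,a}(V),\\ 0&\text{otherwise,}\end{cases} \]
and let $f(t,a)=\sum_{m\in M(a)}\omega(t,a,m)$. We have the inclusions
\begin{equation}\label{eq.inclusions}
V_0\cap aM\subseteq aV_0\subseteq\phi_{m,a}(V),
\end{equation}
so $f(t,a)\leq1$.

Fix the $t_i$, the $a_i$, and elements $m_i\in M(a_i)$ such that the $v_i$ generate $V$. Let $D=\dim(M\oplus N)$, and assume $R\geq D$. There is a union $I$ of $D$ pairs such that the $v_j$ with $j\in I$ generate $V$. Condition on all of the symbols except those linking an index in $I$ to an index outside $I$. By \eqref{eq.reciprocity}, the $s_{ij}$ with $i\notin I$ and $j\in I$ remain independent and uniform. So the sums $\sum_js_{ij}v_j$ for $i\notin I$ are independent and uniform in $V$. It follows that, averaging over the symbols only,
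\begin{equation}\label{eq.crude}
\Pr[\text{(2) holds}]\leq\prod_{i\notin I}\omega(t_i,a_i,m_i).
\end{equation}
There are $O(R^D)$ choices for $I$ and the $m_j$ with $j\in I$. Summing over the other $m_i$ and averaging over the $t_i$ and $a_i$, the expected number of solutions of type $(V,c)$ is
\[ O\Big(R^D\,\E\big[f(t,a)^2\big]^{R-D}\Big). \]
This tends to zero unless $f$ is identically $1$. If $f$ is identically $1$, we call $(V,c)$ a \emph{main} type.

\begin{lemma}\label{lemma.main-types}
Let $(V,c)$ be a main type.
\begin{enumerate}
\item[(a)] The submodule $V_0$ is graded and stable under the image of $\kappa$.
\item[(b)] For every $a\in N$, the set $M(a)$ is a coset of $aV_0$, and $\phi_{m,a}(V)=aV_0$ for all $m\in M(a)$. The elements $(m,a)$ with $a \in N$ and $m\in M(a)$ span $V$.
\item[(c)] If $(V,c')$ is also a main type, then $(c-c')(t)\in V_0$ for all $t\in T$.
\end{enumerate}
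At most $2^{2n^2}$ modules $V$ occur in main types.
\end{lemma}
\begin{proof}
Since $f=1$, each $M(a)$ is non-empty, and both inclusions in \eqref{eq.inclusions} are equalities. In particular $aV_0\subseteq V_0$ for all $a$, so $V_0$ is graded. Every $\chi\in\Omega$ is non-zero, so the subspaces $aV_0$ span $V_0$. This proves (b). Moreover, no term of $f$ vanishes, so
\[ a\big(c(t)+\kappa(t)m\big)\in V_0\qquad\text{for all } t\in T,\ a\in N,\ m\in M(a). \]
Recall that $\kappa(t)$ commutes with $a$. Subtracting this relation for two values of $m$ gives $\kappa(t)aV_0\subseteq V_0$, which completes (a). Subtracting it for $c$ and $c'$ gives $a(c-c')(t)\in V_0$ for all $a$, which proves (c).

Finally, $V_0$ is determined by the subspace $V_{\chi_0}\subseteq M_{\chi_0}$, for which there are at most $2^{n^2}$ choices. Then $V/V_0$ is the graph of an equivariant map $N\to M/V_0$. Such a map is determined by its $\chi_0$-component, for which there are again at most $2^{n^2}$ choices.
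\end{proof}

\subsection{The equations at the auxiliary primes}\label{ss.auxiliary}
Fix a module $V$ that occurs in a main type. We rewrite the sum over all $m_i\in M(a_i)$ as $\prod_i|a_iV_0|$ times an expectation, by choosing the $m_i\in M(a_i)$ independently and uniformly.

Call $(a_i,m_i)_i$ \emph{typical} if, for every $a\in N$ and all $m,m'\in M(a)$, at least three pairs $\{i,i'\}$ have $(a_i,m_i,m_{i'})=(a,m,m')$. The probability of not being typical tends to zero as $R\to\infty$. By \eqref{eq.crude} and Lemma \ref{lemma.main-types}(b), whenever the $v_i$ generate $V$, the probability of (2) is $O(\prod_i|a_iV_0|^{-1})$. Thus the expected number of solutions that have module $V$ and are not typical tends to zero.

\begin{lemma}\label{lemma.auxiliary}
Let $(V,c)$ be a main type. Fix the $t_i$ and a typical $(a_i,m_i)_i$. Averaging over the symbols,
\[ \Pr[\text{\emph{(2)} holds}]\leq 2^{2n^2}\prod_i|a_iV_0|^{-1}. \]
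\end{lemma}
\begin{proof}
The left sides of (2) define an affine function of $(s_{ij})_{i>j}$ with values in $\prod_ia_iV_0$. It suffices to show that the cokernel of its linear part has order at most $2^{2n^2}$.

Let $(\nu_i)\in\prod_i(a_iV_0)^\vee$ annihilate the image of the linear part, and put $y_i=\nu_i\circ\phi_{m_i,a_i}\in V^\vee$. Adding $\sigma$ to $s_{ij}$ adds $\sigma^{-1}$ to $s_{ji}$, so
\[ y_i(\sigma v_j)=y_j(\sigma^{-1}v_i)\qquad\text{for all } i\neq j,\ \sigma\in G . \]
It follows that $(\alpha y_i)(\tau v_j)=y_j(\tau^{-1}\alpha v_i)$ for $i\neq j$, $\alpha\in\F_2[G]$, and $\tau\in G$.

Let $I$ contain exactly one index for each value taken by the $v_i$, and let $k$ be any index. By typicality and Lemma \ref{lemma.main-types}(b), the $v_j$ with $j\in I$ generate $V$, and so do those with $j\notin I\cup\{k\}$. The identity above therefore shows that a relation $\sum_{i\in I\cup\{k\}}\alpha_iv_i=0$ implies $\sum_{i\in I\cup\{k\}}\alpha_iy_i=0$. Hence there is a $G$-linear map $V\to V^\vee$ sending $v_i$ to $y_i$ for every $i$. Restricting functionals to $V_0$, we obtain a $G$-linear map
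\[ \theta:V\to V_0^\vee=\bigoplus_\chi V_\chi^\vee,\qquad\theta(v_i)=\nu_i\circ a_i . \]
The map $\theta$ determines $(\nu_i)$, and by equivariance it is determined by its component $\theta_0:V\to V_{\chi_0}^\vee$.

Let $\chi\in\Omega$ be different from $\chi_0$. Distinct non-zero vectors over $\F_2$ are linearly independent, so there is an $a\in N$ with $\chi(a)=1$ and $\chi_0(a)=0$. Every $(m,a)$ with $m\in M(a)$ is one of the $v_i$, and $aV_{\chi_0}=0$, so $\theta_0(m,a)=0$. Taking differences, $\theta_0$ kills $aV_0$, which contains $V_\chi$. Thus $\theta_0$ factors through $V/\bigoplus_{\chi\neq\chi_0}V_\chi$, which has dimension at most $2n$. Its target has dimension at most $n$, so there are at most $2^{2n^2}$ possibilities.
\end{proof}

\subsection{The equations at \texorpdfstring{$S$}{S}}
We continue with the same $V$. We will use the following bound. If $U$ is induced from a module of dimension at most $n$ for the stabilizer of $\chi_0$, then
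\begin{equation}\label{eq.inflation}
|H^0(G,U)|\leq2^n\qquad\text{and}\qquad|H^1(G,U)|\leq|G|^n .
\end{equation}
This follows from Shapiro's lemma, since any subgroup of $G$ can be generated by at most $\log_2|G|$ elements. It applies to $V_0$, to $M/V_0$, and to $V_0^*=\Hom(V_0,\mu_2)$.

\begin{lemma}\label{lemma.S}
Fix a typical $(a_i,m_i)_i$. Averaging over the $t_i$, and summing over the $c$ for which $(V,c)$ is a main type,
\[ \sum_c\Pr[\text{\emph{(3)} holds}]\leq2^n|G|^{2n}. \]
\end{lemma}
\begin{proof}
Let $\mc{C}\subseteq H^1_S(V_0)$ be the span of the $[t,x]$ with $t\in T$ and $x\in V_0$, and let $\iota:H^1_S(V_0)\to H^1_S(M)$ be the natural map. We have
\[ \sum_i[t_i,m_i]=\sum_{\{i,i'\}}[t_i,m_i+m_{i'}] . \]
The elements $m_i+m_{i'}$ lie in $V_0$, and they span it by typicality. So this sum is the image under $\iota$ of a uniformly distributed element of $\mc{C}$.

By Lemma \ref{lemma.main-types}(c), the difference of two of the classes $c$ maps into the subgroup $H^1(G,M/V_0)$ of $H^1(G_S,M/V_0)$. So the classes $c$ lie in at most $|H^1(G,M/V_0)|$ cosets of the image of $H^1(G_S,V_0)$. Put
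\[ \mc{B}=\loc H^1(G_S,V_0)+\mc{C},\qquad\mc{L}'=\bigoplus_{v\in S}\mc{L}_v(V_0). \]
The sum over one coset is at most $|H^1(G_S,V_0)|$ times the probability that a uniformly distributed element of $\mc{B}$ lies in a given coset of $\mc{L}'$. Therefore
\begin{equation}\label{eq.S-first}
\sum_c\Pr[\text{(3) holds}]\leq|H^1(G,M/V_0)|\cdot\frac{|H^1(G_S,V_0)|\cdot|\mc{L}'|}{|\mc{B}|}.
\end{equation}

Let $E\subseteq H^1(G_S,V_0^*)$ be the group of classes that vanish over $L_w$ for all $w\mid S$, and let $E_0\subseteq E$ be the kernel of $\loc$. By Poitou--Tate duality \cite[Theorem I.4.10]{Milne}, the annihilator of $\loc H^1(G_S,V_0)$ under the local pairings is $\loc H^1(G_S,V_0^*)$. Corestriction is adjoint to restriction, so the annihilator of $\mc{B}$ is $\loc E$. Thus
\[ |\mc{B}|=|H^1_S(V_0)|\cdot|E_0|/|E| . \]
The Greenberg--Wiles formula \cite[Theorem 8.7.9]{NSW}, applied with no local conditions at $S$, reads
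\[ |H^1(G_S,V_0)|=|E_0|\cdot\frac{|H^0(F,V_0)|}{|H^0(F,V_0^*)|}\cdot\prod_{v\in S}\frac{|H^1(F_v,V_0)|}{|H^0(F_v,V_0)|}. \]
So the right side of \eqref{eq.S-first} is at most
\[ |H^1(G,M/V_0)|\cdot|E|\cdot|H^0(F,V_0)|\cdot\prod_{v\in S}\frac{|\mc{L}_v(V_0)|}{|H^0(F_v,V_0)|}. \]
The last product is at most $1$, by Lemma \ref{lemma.main-types}(a) and Lemma \ref{lemma.isogeny}. The restriction to $L$ of a class in $E$ is a homomorphism that is unramified outside $S$ and locally trivial above $S$. It vanishes because $\mc{O}_{L,S}$ is principal, so $E\subseteq H^1(G,V_0^*)$. We conclude by \eqref{eq.inflation}.
\end{proof}

Condition (3) does not involve the symbols, and Lemma \ref{lemma.auxiliary} holds for every choice of the $t_i$. The two lemmas together show that the expected number of typical solutions of main type with a given module $V$ is at most $2^{2n^2}\cdot2^n|G|^{2n}$. By Lemma \ref{lemma.main-types}, there are at most $2^{2n^2}$ such modules. By \S\ref{ss.negligible} and \S\ref{ss.auxiliary}, the expected number of all other solutions tends to zero. This proves Proposition \ref{prop.moment}, and with it Theorem \ref{theorem.twists}. \qed

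\section{Proof of Theorem \ref{theorem.covers}}\label{s.covers}

\subsection{Covers of exponent two}
We first translate Theorem \ref{theorem.twists} into a statement about curves.

\begin{proposition}\label{prop.two-cover}
Let $W/F$ be a curve of genus at least two, and put $n=2g_W$ and $G=\Gal(F(J_W[2])/F)$. Let $N$ be a finite Galois module killed by $2$, and let $Y\to W$ be a geometrically connected $N$-torsor. Then $N^\vee$ is a $G$-submodule of $H^1(W_{\overline{F}},\F_2)$. If $G$ has $r$ orbits on $N^\vee\smallsetminus\{0\}$, there is a $\xi\in H^1(F,N)$ such that the twist $Y^\xi$ satisfies
\[ \rank J_{Y^\xi}(F)\leq\rank J_W(F)+r\left(6n^2+2n\log_2|G|\right). \]
\end{proposition}
\begin{proof}
The first claim restates geometric connectedness. For a non-zero $\chi\in N^\vee$, the quotient $Y/\ker\chi$ is an \'etale double cover of $W$ defined over $K_\chi$. Let $P_\chi$ be its Prym variety, of dimension $g_W-1$, and let $\eta\in J_W[2]$ be the point corresponding to $\chi$. Pullback induces a Galois-equivariant isomorphism $\eta^\perp/\langle\eta\rangle\cong P_\chi[2]$, where $\eta^\perp$ is taken for the Weil pairing \cite{Mumford}. So $P_\chi[2]$ is rational over $L=F(J_W[2])$.

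The covering involution acts on $P_\chi$ by $-1$, so the Prym variety of $Y^\xi/\ker\chi$ is $P_\chi^{\chi\xi}$. Decomposing under the action of $N$ gives an $F$-isogeny
\[ J_{Y^\xi}\sim J_W\times\prod_{k=1}^r\Res_{K_{\chi_k}/F}P_{\chi_k}^{\chi_k\xi}, \]
where the $\chi_k$ represent the orbits. Now apply Theorem \ref{theorem.twists}.
\end{proof}

\subsection{An intermediate cover}
Let $X/F$ have genus $g\geq2$, and write $J=J_X$. Fix a prime $\ell\nmid2g-2$; in particular $\ell$ is odd. Let $S_0$ be a finite set of places containing the infinite places and those above $2\ell$, outside which $X$ has good reduction. Let $e$ be a large integer, and put $\Delta=J[\ell^e]$. From now on, implied constants may depend on $X$, $F$, and $\ell$, but not on $e$.

Pull back multiplication by $\ell^e$ along the morphism $X\to J$ given by $x\mapsto(2g-2)x-K_X$. As $\ell\nmid2g-2$, this gives a geometrically connected $\Delta$-torsor $X_e\to X$, with good reduction outside $S_0$.

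Let $F_e=F(\Delta)$, which contains $\mu_{\ell^e}$. Choose principal primes $(\varpi_1),\ldots,(\varpi_{2g})$ of $F_e$ lying over distinct primes of $F$ outside $S_0$ that split completely in $F_e$. Let $\delta_1,\ldots,\delta_{2g}$ be a basis of $\Hom(\mu_{\ell^e},\Delta)$ over $\mathbb{Z}/\ell^e$. Viewing $\varpi_i$ in $H^1(F_e,\mu_{\ell^e})$, set
\[ \xi_0=\sum_{i=1}^{2g}\cor_{F_e/F}\big(\delta_{i*}\varpi_i\big)\in H^1(F,\Delta). \]
This class is unramified outside the union $S_e$ of $S_0$ and the $2g$ chosen primes of $F$, and it maps the inertia group at $(\varpi_i)$ onto the image of $\delta_i$. Let $W$ be the twist of $X_e$ by $\xi_0$. It has good reduction outside $S_e$. Put
\[ n=2g_W=2+(2g-2)|\Delta|,\qquad H=H^1(W_{\overline{F}},\F_2), \]
and let $G=\Gal(F(J_W[2])/F)$, which acts faithfully on $H$.

The next bound is the d\'evissage used for pro-$\ell$ towers in \cite{Ellenberg}.

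\begin{lemma}\label{lemma.base-rank}
We have $\rank J_W(F)=O(n)$.
\end{lemma}
\begin{proof}
Let $F_1=F(J[\ell])$. The group $\pi_1(X_{F_1})$ acts on a geometric fiber of $W\to X$ by affine transformations whose linear parts are trivial modulo $\ell$. It therefore acts through an $\ell$-group, and the direct image of $\F_\ell$ on $X_{F_1}$ is an iterated extension of constant sheaves. So $J_W[\ell]\cong H^1(W_{\overline{F}},\mu_\ell)$ is an iterated extension of subquotients of $J[\ell]$, and all of its composition factors over $F_1$ are trivial. Descent gives
\[ \rank J_W(F_1)\leq\dim H^1(G_{F_1,S_e},J_W[\ell])\leq n\cdot\dim H^1(G_{F_1,S_e},\F_\ell), \]
where $G_{F_1,S_e}$ is the Galois group of the maximal extension of $F_1$ unramified outside $S_e$. The last dimension is bounded by class field theory, since $F_1$ is fixed and $S_e$ has a bounded number of elements.
\end{proof}

\begin{lemma}\label{lemma.group}
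The deck group $\Delta$ acts faithfully on $H$, and for $1\neq\delta\in\Delta$ we have $\dim H^\delta\leq2+n/3$. The group $G$ contains $\Delta$ as a normal subgroup, the centralizer $G_1$ of $\Delta$ in $G$ has index $\gg\ell^e$, and $\log|G|=O(n)$.
\end{lemma}
\begin{proof}
A non-trivial $\delta$ acts freely on $W_{\overline{F}}$ and has odd order at least $3$. So $H^\delta$ is the cohomology of the quotient curve, and its dimension is at most $2+(n-2)/3$. This proves the first sentence.

The curve $X_e$ has good reduction at the primes $(\varpi_i)$. So the inertia groups at these primes act on $H$ through $\xi_0$ and the deck action, and their images generate $\Delta$. Thus $\Delta\subseteq G$. Conjugation by $G$ preserves $\Delta$ and induces the Galois action on $J[\ell^e]$, so $G/G_1=\Gal(F_e/F)$. This group has order at least $[F(\mu_{\ell^e}):F]\gg\ell^e$ and at most $\ell^{4g^2e}$.

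Each eigenspace of $\Delta$ on $H\otimes\overline{\F}_2$ is the first cohomology of a rank one local system on $X_{\overline{F}}$, so has dimension at most $2g$. The commutant of $\Delta$ in $\End(H)$ therefore has dimension at most $2gn$. Hence $|G_1|\leq2^{2gn}$.
\end{proof}

\subsection{The final cover}
Let $q:W\to X$ be the covering map, let $B=J_W/q^*J$, and let $N=B[2]$. The formula
\[ w\longmapsto|\Delta|\,w-q^*q(w) \]
defines a morphism $W\to B$ over $F$. On first homology it induces $|\Delta|$ times the natural surjection. As $|\Delta|$ is odd, the pullback of multiplication by $2$ on $B$ is a geometrically connected $N$-torsor $Y\to W$. We have $\dim N=n-2g$, and every twist of $Y$ has genus
\begin{equation}\label{eq.genus}
g_Y=1+|N|(g_W-1)\asymp n|N| .
\end{equation}

\begin{lemma}\label{lemma.orbits}
For large $e$, the number of orbits of $G$ on $N^\vee$ is $O\big(|N|/(n\ell^e)\big)$.
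\end{lemma}
\begin{proof}
For $\sigma\in G$, let $\rho(\sigma)$ be the rank of $\sigma-1$ on $N^\vee\subseteq H$. The function $\rho$ is invariant under conjugation and inversion, and $\rho(\sigma\tau)\leq\rho(\sigma)+\rho(\tau)$. For $1\neq\delta\in\Delta$ and large $e$, Lemma \ref{lemma.group} gives
\[ \rho(\delta)\geq n-2g-2-n/3\geq n/2 . \]

Call $\sigma$ \emph{small} if $\rho(\sigma)<n/4$. If $\sigma$ is small and $\delta\in\Delta$, then $\sigma\delta\sigma^{-1}\delta^{-1}$ is an element of $\Delta$ with $\rho<n/2$, so it is trivial. Thus small elements lie in $G_1$. For the same reason, each coset of $\Delta$ contains at most one small element. So the proportion of small elements of $G$ is at most
\[ \frac{1}{[G:G_1]\,|\Delta|}=O\Big(\frac{1}{n\ell^e}\Big). \]
Every other element fixes at most $2^{-n/4}|N|$ vectors. The number of orbits is the average number of fixed vectors, and the lemma follows since $2^{-n/4}=O(1/(n\ell^e))$.
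\end{proof}

Apply Proposition \ref{prop.two-cover} to $Y\to W$. By Lemmas \ref{lemma.base-rank}, \ref{lemma.group}, and \ref{lemma.orbits}, there is a twist $Y^\xi$ with
\[ \rank J_{Y^\xi}(F)=O(n)+O\Big(\frac{|N|}{n\ell^e}\cdot n^2\Big)=O\Big(\frac{g_Y}{\ell^e}\Big), \]
where the last step uses \eqref{eq.genus}. The composite $Y^\xi\to W\to X$ is a geometrically connected finite \'etale cover defined over $F$. Finally,
\[ \log g_Y\asymp n\asymp\ell^{2ge}, \]
so $\ell^{-e}=O\big((\log g_Y)^{-1/(2g)}\big)$. Letting $e$ tend to infinity proves Theorem \ref{theorem.covers}. \qed

\end{document}
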